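\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bes}{\mathfrak b}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The exact law of the tachyon field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

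\begin{abstract}
The tachyon fields of $2D$ string theory are the complex Gaussian multiplicative chaoses $e^{(2-\beta)X+i\beta Y}$, $0<\beta<1$. We compute the law of their total masses. On the critical Liouville disk and sphere, we express the joint Laplace transform of the area and of any finite family of tachyons with commensurate momenta through the Fermi curve of matrix quantum mechanics. This proves, in genus zero, that these random fields have the correlation functions predicted by the $c=1$ matrix model. In particular, the squared modulus of the tachyon on the unit area sphere has a Mittag-Leffler law of parameter $1-\beta$. We also solve sine-Liouville gravity on the disk up to its critical point, where we find the exponent of pure gravity.
\end{abstract}

\noindent{\bf Key words or phrases:} complex Gaussian multiplicative chaos, tachyon fields, critical Liouville quantum gravity, CLE$_4$, matrix quantum mechanics.

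\section{Introduction}

Given two independent Gaussian free fields (GFFs) $X$ and $Y$ on a surface and a number $\beta\in(0,1)$, the tachyon field of momentum $\beta$ is the random distribution formally written as
\begin{equation}\label{tach}
e^{\gamma X(z)+i\beta Y(z)}\,\dd z,\qquad \gamma=2-\beta .
\end{equation}
Lacoin, Rhodes and Vargas \cite{LRV} constructed it as the limit of $\gep^{(\gamma^2-\beta^2)/2}e^{\gamma X_\gep+i\beta Y_\gep}\dd z$, where $X_\gep$ and $Y_\gep$ are circle averages. It lies on the frontier between the phases I and II of complex multiplicative chaos. They showed that this frontier consists precisely of the parameters for which the limit is conformally invariant in critical Liouville quantum gravity. Together with the area, the tachyons are the basic observables of $2D$ string theory.

Physicists expect this theory to be solved exactly by a system of free fermions, called matrix quantum mechanics (see \cite{Kl}). It is then natural to ask whether the fields \eqref{tach} have the correlation functions which the matrix model predicts. We prove that they do, on the disk and on the sphere, in the whole range $0<\beta<1$. The simplest consequence concerns the suitably normalized total mass $\Theta_\beta$ of \eqref{tach} on the unit area sphere. Its argument is uniform, and
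\begin{equation}\label{ML}
\E|\Theta_\beta|^{2n}=(1-\beta)^n\,\frac{n!}{\Gamma(1+n(1-\beta))},\qquad n\ge0 .
\end{equation}
These are the moments of a Mittag-Leffler law.

\subsection{Previous related works}

The convergence of complex chaos has been studied further since \cite{LRV}; see for instance \cite{JSW,La}. For real chaos, Liouville theory has produced exact results such as the DOZZ formula \cite{KRV} and the Fyodorov--Bouchaud formula \cite{Re}. We know of no earlier exact formula for the law of \eqref{tach}.

The answer comes from physics. Moore \cite{Mo} found the $2n$-point amplitudes which correspond to \eqref{ML} by expanding the matrix model, and Hsu and Kutasov \cite{HK} analyzed the resulting flow to pure gravity. General tachyon backgrounds are governed by the Toda hierarchy \cite{DMP,KKK}. The description by a curve that we use is due to Alexandrov, Kazakov and Kostov \cite{AKK}. On the worldsheet side, the agreement has been checked for resonant amplitudes \cite{DK}, numerically \cite{BRY}, and to first order in the coupling on the disk \cite{Al}. See \cite{CER,Ko25} for recent developments.

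Our main probabilistic input is the theorem of Ang and Gwynne \cite{AG} on the decomposition of the critical disk along CLE$_4$ loops, which builds on \cite{MSW,AHPS}. The loop lengths form the multiplicative cascade of \cite{CCM}, whose derivative martingale is studied in \cite{ADH}. Approximating chaos by level sets of the field is an idea of \cite{APS1} in the real case and of \cite{SSV} in the imaginary case. The equation that we solve is a probabilistic form of Kostov's loop equation for strings with discrete target space \cite{Ko92}.

\subsection{Content of the paper}

Section \ref{setup} defines the surfaces, the tachyons and the Fermi curve. Section \ref{disk} gives the law on the disk (Theorem \ref{thdisk}). We first show that the tachyon is the limit of a complex martingale built from the lengths and heights of the level loops of $Y$. For $\beta\geq1/2$ the natural sum over loops does not represent the tachyon and has to be renormalized; we identify the correct sum by analytic continuation in $\beta$. We then solve the fixed point equation of the cascade by a contour integral. Section \ref{sphere} gives the law on the sphere (Theorem \ref{thsphere}), by shrinking the boundary of the disk. We do not treat higher genus or winding modes.

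\subsection{Applications in $2D$-string theory}

Section \ref{appl} specializes the results to a single momentum. We prove \eqref{ML}, hence Moore's formula, and we compute the joint characteristic function of the area and the tachyon on the disk. We also find the exact range of couplings for which the sine-Liouville interaction $e^{\gamma X}\cos(\beta Y)$ can be added to the action, and the singularity at the end of this range.

\section{Setup}\label{setup}

\subsection{Critical surfaces}

All free fields have covariance $-\log|z-w|+O(1)$ in the bulk. A conformal map $\phi$ transports a field $X$ to $X^\phi=X\circ\phi+2\log|\phi'|$, and a surface is a field modulo these maps. We write $M'$ for the critical area measure and $\nu$ for the critical boundary measure, with total mass $|\nu|$. Adding a constant $c$ to $X$ multiplies them by $e^{2c}$ and $e^c$ respectively.

Let $\bes$ be a two-sided three-dimensional Bessel process with $\bes(0)=0$. The \emph{lateral part} of a field on a strip or a cylinder is what remains after subtracting its mean on each cross-section.
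\begin{itemize}
\item On $\R\times(0,\pi)$, add $-\sqrt2\,\bes(t)$ to an independent lateral part of a free boundary GFF, and subtract $\log|\nu|$. This is the \emph{unit length disk} of \cite{AHPS,AG}. We embed it in the unit disk $\D$ and call the field $X$. The disk of length $\ell$ is $X+\log\ell$.
\item On $\R\times(\R/2\pi\mathbb Z)$, add $-\bes(t)$ to an independent lateral part $h^\dagger$ of a GFF, and add the constant which makes the area equal to $1$. This is the \emph{unit area sphere}, that is, the construction of \cite{DMS} at the critical parameter.
\end{itemize}

\subsection{The tachyon fields}

Let $Y$ be a Dirichlet GFF on $\D$, independent of $X$, with covariance $G$. Write $\CR(z,U)$ for the conformal radius, and $\CR(z)=1-|z|^2$. For $\gamma=2-\beta$ set
\[
M_\beta(\dd z)=\lim_{\gep\to0}\gep^{\gamma^2/2}e^{\gamma X_\gep(z)}\dd z,\qquad \cR_\beta(\dd z)=\CR(z)^{-\beta^2/2}M_\beta(\dd z).
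\]
Since $2+\gamma^2/2-\beta^2/2=2\gamma$, the measure $\cR_\beta$ is invariant under changes of coordinates. Define the energy
\[
\cE(f)=\iint f(z)\overline{f(w)}\,e^{\beta^2G(z,w)}\,\cR_\beta(\dd z)\cR_\beta(\dd w).
\]
It is finite for bounded $f$ with compact support, by (K1) below. Conditionally on $X$, the integrals $\gep^{-\beta^2/2}\int fe^{i\beta Y_\gep}\dd M_\beta$ therefore converge in $L^2$. The limit $\mathcal T_\beta(f)$ has conditional mean $\cR_\beta(f)$ and conditional second moment $\cE(f)$. It is the tachyon of \cite{LRV}, because both have the same conditional expectation given $X$ after multiplication by $e^{i(Y,\psi)}$, for every test function $\psi$. We will see that $\cE(1)<\infty$, so the total mass $\mathcal T_\beta(1)$ is well defined.

The area of the unit length disk is the duration of a Brownian half-plane excursion \cite{AHPS}, so it is a multiple of an inverse exponential variable. We set
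\[
A=c\,M'(\D),\qquad T_\beta=c_\beta\,\mathcal T_\beta(1),\qquad T_{-\beta}=\overline{T_\beta},
\]
with the constants chosen so that, on the unit length disk,
\begin{equation}\label{norm}
1/A\ \text{ is a standard exponential variable},\qquad \E\,T_\beta=\Gamma(\beta).
\end{equation}
The same constants are used on all surfaces. On the disk of length $\ell$, these variables become $\ell^2A$ and $\ell^{2-\beta}T_\beta$. They take the same value in Haar-almost every embedding, so we regard them as functions of the surface decorated by $Y$.

\subsection{The Fermi curve}

Fix $p_0>0$ and an integer $N\geq1$ with $Np_0<1$. Put $P=\{p_0,2p_0,\dots,Np_0\}$ and $P^\pm=P\cup(-P)$. For complex $(m,a,b)$ close to $(1,0,0)$, consider
\begin{equation}\label{curve}
x_+(v)=me^{v}\Big(1+\sum_{p\in P}a_pe^{-pv}\Big),\qquad x_-(v)=me^{-v}\Big(1+\sum_{p\in P}b_pe^{pv}\Big),\qquad x=x_++x_- .
\end{equation}
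The product $x_+x_-$ is a Laurent polynomial in $e^{p_0v}$, and $x_\pm^p$ is a Laurent series with leading term $m^pe^{\pm pv}$. Hence there are unique numbers $\mu$ and $(t_p)_{p\in P^\pm}$, the \emph{couplings}, such that
\begin{equation}\label{string}
x_+x_-=\mu+\sum_{p\in P}t_{\pm p}\,x_\pm^{\,p}+O(e^{-p_0|v|})\qquad\text{as }v\to\pm\infty .
\end{equation}
The same $\mu$ appears at both ends. Indeed it is the constant term of $x_-x_+'$ at one end and of $-x_+x_-'$ at the other, and $(x_+x_-)'$ has no constant term. Equations \eqref{string} are the string equations of \cite{AKK}.

Up to errors $O(|a||b|)$, we have $\mu=m^2$, $t_p=m^{2-p}b_p$ and $t_{-p}=m^{2-p}a_p$. So the map $(m,a,b)\mapsto(\mu,t)$ is locally invertible. Multiplying $m$ by $\ell$ multiplies $\mu$ by $\ell^2$ and $t_p$ by $\ell^{2-|p|}$. Thus, for $\eta$ small, any couplings with
\begin{equation}\label{range}
\mu>0,\qquad |t_p|\le\eta\,\mu^{1-|p|/2}\quad(p\in P^\pm)
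\end{equation}
define a unique curve \eqref{curve} close to $\sqrt\mu\,e^{\pm v}$. We call it the \emph{Fermi curve}.

\subsection{A toolbox of useful results}

We use the following known facts.

\medskip\noindent{\bf (K1) Moments.} For a Dirichlet GFF and a compact set $K$, the integral $\iint_{K^2}|z-w|^{-\beta^2}M_\beta(\dd z)M_\beta(\dd w)$ has a finite moment of order $1/2$ \cite[Sections 3.2 and 6.2]{LRV}. The critical chaos of a box or of a boundary arc has finite moments of all orders in $(-\infty,1)$ \cite{Po21}.

\medskip\noindent{\bf (K2) Level loops} \cite{ASW,ALS}. The field $Y$ determines a nested CLE$_4$ with labels, and is determined by it. Index the loops by finite words $u$ of integers, the empty word standing for $\partial\D$. The labels satisfy $y_\emptyset=0$ and $y_{ui}=y_u+\pi\epsilon_{ui}$, where the $\epsilon_u$ are independent fair signs, independent of the loops.

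The field $Y$ also determines a \emph{two-valued set} with labels $\pm\pi/2$. Given this set, $Y$ is equal in each complementary component to the label plus an independent Dirichlet GFF. If $O$ is the component of a fixed point $z$, its label and $\log(\CR(z)/\CR(z,O))$ are jointly distributed as the exit point and the exit time of Brownian motion from $(-\pi/2,\pi/2)$. The outermost CLE$_4$ loops are obtained by repeating this construction in each component until the label reaches $\pm\pi$.

\medskip\noindent{\bf (K3) Loop lengths} \cite[Theorems 1.1 and 1.2]{AG}. Let $\ell_u$ be the length of the loop $u$ on the unit length disk, siblings being ranked by decreasing length. Given $(\ell_i)_{i\geq1}$, the surfaces inside the outermost loops are independent disks with these lengths. Let $\zeta$ be the centered L\'evy process with L\'evy measure $s^{-5/2}\ind_{s>0}\dd s$. Let $\tau_\ell$ be its hitting time of $-\ell$, and $\tau=\tau_1$. Then $(\ell_i)$ is distributed as the ranked jumps of $\zeta$ before $\tau$, under the law weighted by $1/\tau$.

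\medskip\noindent{\bf (K4) The cascade.} We have $\E e^{-\lambda\zeta_r}=\exp(\frac{4\sqrt\pi}3r\lambda^{3/2})$, whence $\E[1/\tau_\ell]=\pi\ell^{-3/2}$. All negative moments of $\tau$ are finite, and $\Pb(\tau>r)\le Cr^{-2/3}$. By the first moment formula of \cite{CCM},
\begin{equation}\label{biggins}
\E\sum_if(\ell_i)=\frac1\pi\int_0^\infty\frac{f(s)\,s^{-5/2}}{1+s}\dd s,\qquad\text{so}\qquad \E\sum_i\ell_i^\theta=\frac1{\cos(\pi(\theta-2))}\quad\text{for }\tfrac32<\theta<\tfrac52 .
\end{equation}
At $\theta=2$ this function equals $1$ and has zero derivative. Therefore $\sum_{|u|=n}\ell_u^2\to0$ almost surely \cite{Ly}.

\medskip
We also use the von Bahr--Esseen inequality: $\E|\sum\xi_j|^q\le C\sum\E|\xi_j|^q$ for independent centered variables and $1\le q\le2$.

\subsection{Two preliminary statements}

Let $h$ be the free boundary GFF on $\D$ with zero mean on $\partial\D$. Let $\dd\phi$ be the Haar measure on the conformal automorphisms of $\D$, normalized so that $\phi(0)$ is distributed according to hyperbolic area. The first statement identifies the disk with the Polyakov path integral. It is the critical version of a theorem of \cite{AHS}, and is proved in Appendix \ref{appA}.

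\begin{proposition}\label{polyakov}
There is $C_0\in(0,\infty)$ such that, for every measurable $F\ge0$,
\begin{equation}\label{palm}
\E\int F(X^\phi)\,\dd\phi=C_0\,\E\big[|\nu_h|^2\,F(h-\log|\nu_h|)\big].
\end{equation}
Moreover, the disk has an embedding in which $X=X^0+H$, where $X^0$ is a Dirichlet GFF and $H$ is an independent harmonic function.
\end{proposition}

We work in this embedding from now on. Set $g(\phi)=\sup_{B(0,1/2)}e^{H^\phi}$. Fix a smooth radial function $\chi\ge0$ supported in $B(0,1/4)$ with $\int\chi\circ\phi^{-1}\dd\phi\equiv1$. The next statement is proved in Section \ref{boundary}.

\begin{proposition}\label{moments}
\begin{enumerate}
\item For every $a>1$, the variable $\Sigma_a=\int g(\phi)^a\dd\phi$ belongs to $L^2$.
\item We have $\E[\cE(1)^{1/2}]<\infty$. In particular $T_\beta$ is well defined and integrable.
\item For $\beta_0\in(0,1)$ and $q=2/(2-\beta_0)$, the map $\beta\mapsto\cR_\beta(\D)$ extends to an analytic map from a complex neighborhood of $\beta_0$ to $L^q$.
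\end{enumerate}
\end{proposition}

We write $R_\beta=\cR_\beta(\D)/\E\cR_\beta(\D)$, so that $\E[T_\beta\mid X]=\Gamma(\beta)R_\beta$.

\section{Study of the disk}\label{disk}

\subsection{Results and organization of the proofs}

\begin{theorem}{\bf (Exact law on the disk)}\label{thdisk}
There is $\eta>0$, depending only on $P$, such that on the unit length disk and for all couplings satisfying \eqref{range},
\begin{equation}\label{main}
\E\Big[\exp\Big(-\mu A-\sum_{p\in P^\pm}t_pT_p\Big)\Big]=\int_\R e^{-x_+(v)-x_-(v)}\,x_+'(v)\,\dd v ,
\end{equation}
where $x_\pm$ is the Fermi curve. The expectation converges absolutely.
\end{theorem}

\begin{rem}
Formula \eqref{main} determines the joint law of $A$ and $(T_p)_{p\in P}$. Its Taylor coefficients in $t$ give all the amplitudes $\E[e^{-\mu A}T_{p_1}\cdots T_{p_n}]$. Every finite set of rational momenta in $(0,1)$ is contained in some $P$.
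\end{rem}

Section \ref{seccascade} expresses $A$ and $T_\beta$ through the lengths and labels of the loops. Section \ref{secloop} shows that the right-hand side of \eqref{main} solves the fixed point equation of the cascade. Section \ref{secproof} combines the two.

\subsection{The tachyon as a cascade}\label{seccascade}

Attach independent fair signs $\epsilon_r$ to the jumps $\Delta_r$ of $\zeta$. Define
\begin{equation}\label{defL}
\kappa_\beta(\delta)=\frac{\cos(\pi\beta)}{1/2-\beta}\,\delta^{1/2-\beta},\qquad L_r(\beta)=\lim_{\delta\to0}\Big(\sum_{r'\le r,\ \Delta_{r'}>\delta}\Delta_{r'}^{2-\beta}e^{i\pi\beta\epsilon_{r'}}+r\,\kappa_\beta(\delta)\Big).
\end{equation}
The function $\kappa_\beta$ is entire in $\beta$, with $\kappa_{1/2}=\pi$. The L\'evy process $L(\beta)$ is the sum of three terms: the contribution of the jumps $\Delta>1$, the compensated contribution of the jumps $\Delta\le1$, and the drift $r\kappa_\beta(1)$. It is almost surely analytic on $\{\re\beta<1\}$.

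Let $S_\beta=L_\tau(\beta)$ under the law weighted by $1/\tau$. The time $\tau$ can be read off the number of small jumps, so by (K3) we may view $S_\beta$ as a function of $(\ell_i,\epsilon_i)_{i\geq1}$. For $\beta<1/2$ it is simply $\sum_i\ell_i^{2-\beta}e^{i\pi\beta\epsilon_i}$. Let $S^u_\beta$ be the same function of $(\ell_{ui}/\ell_u,\epsilon_{ui})_{i\geq1}$, and set
\begin{equation}\label{defW}
W_n(\beta)=1+\sum_{|u|<n}e^{i\beta y_u}\ell_u^{2-\beta}\,(S^u_\beta-1).
\end{equation}
For real $\beta$ we put $L(-\beta)=\overline{L(\beta)}$, and similarly for $S$ and $W_n$.

\begin{theorem}{\bf (Cascade representation)}\label{thcascade}
For every $\beta\in(0,1)$, the following limits hold in probability:
\[
A=\lim_{n\to\infty}2\sum_{|u|=n}\ell_u^2\log\frac1{\ell_u},\qquad T_\beta=\Gamma(\beta)\lim_{n\to\infty}W_n(\beta).
\]
\end{theorem}

Let $A^u$ and $R^u_\beta$ be the variables $A$ and $R_\beta$ of the surface inside the loop $u$, rescaled to unit length. By iterating (K3), those with $|u|=n$ are i.i.d.\ and independent of the lengths and labels up to generation $n$. Put
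\[
V_n(\beta)=\sum_{|u|=n}e^{i\beta y_u}\ell_u^{2-\beta}\,(R^u_\beta-1).
\]

\begin{lemma}\label{analytic}
The series $W_n$ and $V_n$ converge, and they are analytic maps from a complex neighborhood of $(0,1)$ to $L^1$. Moreover $\E S_\beta=1$.
\end{lemma}

\begin{proof}
Fix $\beta_0\in(0,1)$ and let $q=\min(3/2,\,2/(2-\beta_0))$. For $\beta$ near $\beta_0$, set $\gamma^*=\max(\re\gamma,3/2)$. Then $q\re\gamma>3/2$ and $q\gamma^*<5/2$.

We first bound $S_\beta$ in $L^q$. Let $K$ be the maximum of $\tau^{2/3}$ and of the jumps before $\tau$. By (K4), the event $\{K>s\}$ has weighted probability $O(s^{-5/2})$. On $\{K\le2^k\}$, the variable $|S_\beta|$ is at most the supremum over $[0,2^{3k/2}]$ of $|L(\beta)|$ with the jumps $\Delta>2^k$ removed. By Doob's inequality and the formula for Poisson cumulants, each $L^s$ norm of this supremum is $O((k+1)2^{k\gamma^*})$. This remains true under the weighted law, since $1/\tau\in L^2$. H\"older's inequality gives
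\[
\E|S_\beta|^q\le C_s\sum_{k\ge0}(k+1)^q\,2^{kq\gamma^*}\,2^{-\frac52k(1-1/s)},
\]
which is finite for large $s$. Being almost surely analytic and locally bounded in $L^q$, $S_\beta$ is analytic in $L^q$. Its mean is $1$ for $\beta<1/2$ by \eqref{biggins}, hence for all $\beta$.

The variable $R_\beta$ is analytic in $L^q$ by Proposition \ref{moments}. Within one generation, the terms of $W_n$ and $V_n$ are conditionally independent and centered. Also $\E\sum_{|u|=k}\ell_u^{q\re\gamma}<\infty$ by \eqref{biggins}. By the von Bahr--Esseen inequality, both series converge in $L^q$, locally uniformly in $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcascade}]
\emph{The area.} The complement of the interiors of the loops of generation $n$ is independent of $X$ and has zero Lebesgue measure. Hence $A=\sum_{|u|=n}\ell_u^2A^u$. Condition on the lengths and truncate each term at $1$. By \eqref{norm}, the truncation changes the sum with probability at most $\sum\ell_u^2$. The truncated terms have variance at most $\ell_u^2$ and mean $2\ell_u^2\log(1/\ell_u)+O(\ell_u^2)$. We conclude by (K4).

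\medskip
\emph{The tachyon, Step 1: finite explorations.} Fix $n$. Apply $k$ rounds of the two-valued set construction of (K2), never exploring inside a loop of generation $n$. Let $\cG_{k,n}$ be generated by $X$ and this exploration. For a point $z$, let $O_k(z)$ be its component and $y_k(z)$ its label. Put
\[
\Xi_k(z)=e^{i\beta y_k(z)}\big(\CR(z)/\CR(z,O_k(z))\big)^{\beta^2/2}.
\]
The exit time of $(-\pi/2,\pi/2)$ has exponential moments of all orders below $1/2$. So $\E|\Xi_k(z)|$ is finite for $\re(\beta^2)<1$, locally uniformly in $\beta$, and it does not depend on $z$.

If $B(z,\gep)\subset O_k(z)$, the conditional mean of $\gep^{-\beta^2/2}e^{i\beta Y_\gep(z)}$ given the exploration is $\CR(z)^{-\beta^2/2}\Xi_k(z)$. Otherwise it is bounded by $\gep^{-\beta^2/2}$, hence by a constant times $\CR(z)^{-\beta^2/2}|\Xi_k(z)|$, by Koebe's theorem. The exploration is independent of $X$, so dominated convergence gives, for all $\beta\in(0,1)$,
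\begin{equation}\label{finite}
\E[T_\beta\mid\cG_{k,n}]=c_\beta\int_\D\Xi_k\,\dd\cR_\beta .
\end{equation}

\emph{Step 2: the case $\beta<1/2$.} Let $\cG_n=\bigvee_k\cG_{k,n}$. We claim that
\begin{equation}\label{key}
\E[T_\beta\mid\cG_n]=\Gamma(\beta)\big(W_n(\beta)+V_n(\beta)\big).
\end{equation}
For $\beta<1/2$, the exit time of $(-\pi,\pi)$ has an exponential moment of order $\beta^2/2$. Hence $\sup_k|\Xi_k(z)|$ is integrable, and we may let $k\to\infty$ in \eqref{finite}. The limit is $\Gamma(\beta)\sum_{|u|=n}e^{i\beta y_u}\ell_u^{\gamma}R^u_\beta$. In this range of $\beta$ the sum \eqref{defW} telescopes to $\sum_{|u|=n}e^{i\beta y_u}\ell_u^\gamma$, which proves \eqref{key}.

\emph{Step 3: analytic continuation.} Fix $k$ and let $\Phi=\Phi_1\Phi_2\,e^{i(X^0,\psi)}$. Here $\Phi_1$ is a bounded function of the first $k$ rounds, $\Phi_2$ is a bounded function of $H$, and $\psi\in C_c^\infty(\D)$. By \eqref{finite} and a Gaussian computation,
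\[
\E[T_\beta\Phi]=c_\beta\,e^{-\frac12\mathrm{Var}(X^0,\psi)}\int_\D\E[\Phi_1\Xi_k(z)]\;\E[\Phi_2e^{\gamma H(z)}]\;e^{i\gamma G\psi(z)}\,\CR(z)^{2\gamma-2}\,\dd z .
\]
If $\phi(0)=z$, then $\CR(z)^2e^{H(z)}\le g(\phi)$. By Proposition \ref{moments}, the right-hand side is therefore analytic in $\beta$ in a neighborhood of $(0,1)$. By Lemma \ref{analytic}, so is $\Gamma(\beta)\E[(W_n+V_n)\Phi]$. These two functions agree for $\beta<1/2$, hence on $(0,1)$.

The variables $\Phi$ separate the points of $L^1(\cG_{k,n})$. Thus $T_\beta$ and $\Gamma(\beta)(W_n+V_n)$ have the same conditional expectation given $\cG_{k,n}$. The latter variable is $\cG_n$-measurable, so letting $k\to\infty$ proves \eqref{key} for all $\beta\in(0,1)$.

\emph{Step 4: conclusion.} The $\sigma$-fields $\cG_n$ increase to $\sigma(X,Y)$, so the left-hand side of \eqref{key} tends to $T_\beta$. Take $q=2/\gamma$. Given the lengths and labels up to generation $n$, the conditional mean of $|V_n|^q$ is at most $C\,\E|R_\beta-1|^q\sum_{|u|=n}\ell_u^2$. This tends to $0$ by Proposition \ref{moments} and (K4).
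\end{proof}

\subsection{The loop equation}\label{secloop}

Let $(m,a,b)$ range over a small polydisc $\cN$ centered at $(1,0,0)$. We take it so small that, on the strip $|\im v|\le\pi$, the functions $x_\pm(v)-e^{\pm v}$ and their first two derivatives are bounded by $\frac1{10}\cosh(\re v)$. For $y\in\R$, the curve
\[
x_\pm^y(v)=e^{\mp iy}x_\pm(v+iy)
\]
also has its parameters in $\cN$, and its couplings are $\mu$ and $t_pe^{ipy}$. Set
\begin{equation}\label{defZ}
Z(\ell,y)=\ell\int_\R e^{-\ell x^y}\dd x^y_+,\qquad \widetilde Z(\ell,y)=Z(\ell,y)\exp\Big(\sum_{p\in P^\pm}t_p\Gamma(|p|)e^{ipy}\ell^{2-|p|}\Big).
\end{equation}

\begin{lemma}\label{expansion}
Uniformly in $\cN$ and $y$, we have $|Z(\ell,y)|\le Ce^{-\ell/2}$. For $\ell\le1$,
\begin{equation}\label{small}
Z(\ell,y)=1-\sum_{p\in P^\pm}t_p\Gamma(|p|)e^{ipy}\ell^{2-|p|}-2\mu\ell^2\log\tfrac1\ell+O(\ell^2).
\end{equation}
Consequently $\widetilde Z(\ell,y)=1-2\mu\ell^2\log\frac1\ell+O(\ell^2)$. The bounds are locally uniform in $p_0$.
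\end{lemma}

\begin{proof}
We may take $y=0$. The first bound follows from $\re x\ge\cosh v$. On the negative half-line, write $\dd x_+=\dd x-\dd x_-$. This gives $Z=I_++I_--e^{-\ell x(0)}$, where $I_+=\ell\int_0^\infty e^{-\ell x}\dd x_+$ and $I_-$ is the symmetric expression. Since $x_-$ is bounded for $v\ge0$,
\[
I_+=e^{-\ell x_+(0)}-\ell^2\int_0^\infty e^{-\ell x_+}x_-\,\dd x_++O(\ell^2).
\]
By \eqref{string}, $x_-=\mu/x_++\sum_{p\in P}t_px_+^{p-1}+O(e^{-(1+p_0)v})$. Hence the last integral equals $\mu\log\frac1\ell+\sum_{p\in P}t_p\Gamma(p)\ell^{-p}+O(1)$. Finally $e^{-\ell x_+(0)}+e^{-\ell x_-(0)}-e^{-\ell x(0)}=1+O(\ell^2)$. The claim on $\widetilde Z$ follows because $4-|p|-|p'|>2$.
\end{proof}

\begin{proposition}{\bf (Loop equation)}\label{loop}
If $\cN$ is small enough, then for every $\ell>0$,
\begin{equation}\label{loopeq}
Z(\ell,0)=\E\Big[\exp\Big(-\sum_{p\in P^\pm}t_p\Gamma(|p|)\,\ell^{2-|p|}S_p\Big)\prod_{i\geq1}\widetilde Z(\ell\ell_i,\pi\epsilon_i)\Big].
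\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a L\'evy exponent.} Let $k(\delta)=\sum_{p\in P^\pm}t_p\Gamma(|p|)\kappa_{|p|}(\delta)$. Under the unweighted law of $\zeta$, consider
\[
\Pi_r=e^{-\sum_pt_p\Gamma(|p|)L_r(p)}\prod_{r'\le r}\widetilde Z(\Delta_{r'},\pi\epsilon_{r'})=\lim_{\delta\to0}e^{-rk(\delta)}\prod_{r'\le r,\ \Delta_{r'}>\delta}Z(\Delta_{r'},\pi\epsilon_{r'}).
\]
By scaling and (K4), the right-hand side of \eqref{loopeq} is $\pi^{-1}\ell^{3/2}\,\E[\Pi_{\tau_\ell}/\tau_\ell]$. Put $\overline Z(s)=\frac12(Z(s,\pi)+Z(s,-\pi))$. For $\lambda\geq0$, define
\begin{align*}
\Psi(\lambda)&=\lim_{\delta\to0}\Big[\int_\delta^\infty\big(e^{-\lambda s}\overline Z(s)-1+\lambda s\big)s^{-5/2}\dd s-k(\delta)\Big],\\
\Psi_2&=\lim_{\delta\to0}\Big[\int_\delta^\infty\Big(\frac{|Z(s,\pi)|^2+|Z(s,-\pi)|^2}2-1\Big)s^{-5/2}\dd s-2\re k(\delta)\Big].
\end{align*}
By Lemma \ref{expansion}, these limits exist and are continuous in $(m,a,b)$ and in $p_0$. The exponential formula for Poisson processes gives
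\[
\E[e^{-\lambda\zeta_r}\Pi_r]=e^{r\Psi(\lambda)},\qquad \E|\Pi_r|^2\le e^{r\Psi_2}.
\]
The passage to the limit $\delta\to0$ is justified by the bound on second moments which the same formula provides.

At $(1,0,0)$ we have $Z(s,y)=\E e^{-s^2A}\in(0,1)$, so $\Psi_2<0$. Shrink $\cN$ so that $\Psi_2\le-c<0$ throughout. Applying Doob's inequality to the martingale $e^{-r\Psi(0)}\Pi_r$ on each unit interval, we see that $\sup_r|\Pi_r|$ is bounded in $L^2$, uniformly on $\cN$.

This has two consequences. First, both sides of \eqref{loopeq} are analytic on $\cN$, so we may assume that $(m,a,b)$ is real. Second, if $\Psi(\lambda)\ge0$, the martingale $e^{-\lambda\zeta_r-r\Psi(\lambda)}\Pi_r$ is dominated up to time $\tau_\ell$. Optional stopping then gives
\begin{equation}\label{stop}
\E\big[e^{-\Psi(\lambda)\tau_\ell}\,\Pi_{\tau_\ell}\big]=e^{-\lambda\ell}.
\end{equation}

\emph{Step 2: a contour integral.} For real parameters, $x$ is strictly convex on $\R$, with minimum $\lambda_0>0$. Define
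\[
J(\lambda)=\int_\R(\lambda-x)_+^{1/2}\,\dd x_+=\frac12\int_\R(\lambda-x)_+^{1/2}\,\dd(x_+-x_-).
\]
Since $x_+-x_-$ is increasing, $J$ is an increasing bijection from $[\lambda_0,\infty)$ onto $[0,\infty)$. By Fubini's theorem,
\begin{equation}\label{lapJ}
2\sqrt\pi\int_{\lambda_0}^\infty e^{-\lambda s}J(\lambda)\,\dd\lambda=\pi s^{-5/2}Z(s,0).
\end{equation}
We claim that
\begin{equation}\label{claim}
\Psi=2\sqrt\pi\,J\qquad\text{on }[\lambda_0,\infty).
\end{equation}
Fix $\lambda>\lambda_0$. Differentiating $\Psi$ twice and inserting \eqref{defZ}, we get
\[
\Psi''(\lambda)=\int_0^\infty e^{-\lambda s}\overline Z(s)s^{-1/2}\dd s=\frac{\sqrt\pi}4\,(K_++K_-),\qquad K_\pm=\int_\R(\lambda+x^{\pm\pi})^{-3/2}\,\dd x_+^{\pm\pi}.
\]
The key fact is that $x_+^{\pm\pi}(v)=-x_+(v\pm i\pi)$, and likewise for $x_-$. So $K_+$ and $K_-$ are integrals along the two sides of the strip $|\im v|\le\pi$.

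On these sides $|2\cosh v-\lambda|=2\cosh(\re v)+\lambda$. By Rouch\'e's theorem, $x-\lambda$ has exactly two zeros in the strip. They are the real zeros $v_-<v_+$. Thus $f=(x-\lambda)^{1/2}$ has a single-valued branch on the strip slit along $[v_-,v_+]$, which is positive for $v>v_+$. It equals $\pm i(\lambda-x)^{1/2}$ on the upper and lower sides of the slit. It also equals $\pm i(\lambda-x)^{1/2}$ on $\R\pm i\pi$, as one sees from $f\sim\sqrt m\,e^{v/2}$ when $\re v\to+\infty$.

Integrate counterclockwise along a long rectangle bounded by $\im v=\pm\pi$. Collapsing the contour onto the slit gives
\[
\oint f\,\dd x_+=-2iJ(\lambda),\qquad\text{and therefore}\qquad\oint f^{-3}\,\dd x_+=8iJ''(\lambda).
\]
In the second integral, the vertical sides contribute $O(e^{-|\re v|/2})$. The lower side tends to $iK_-$, and the upper side, traversed backwards, tends to $iK_+$. Hence $K_++K_-=8J''$, that is, $\Psi''=2\sqrt\pi J''$.

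\emph{Step 3: the affine term.} We now know that $\Psi-2\sqrt\pi J=\alpha_1\lambda+\alpha_0$ on $(\lambda_0,\infty)$. Suppose first that $1/2\notin P$. Then $\Psi(\lambda)$ is the Hadamard finite part of $\int_0^\infty e^{-\lambda s}\overline Z(s)s^{-5/2}\dd s$. By \eqref{small}, as $\lambda\to\infty$, it is a linear combination of $\lambda^{3/2}$ and the powers $\lambda^{p-1/2}$, $p\in P$, up to an error $O(\lambda^{-1/4})$.

As $s\to0$, the Laplace transform of $\Psi\ind_{(\lambda_0,\infty)}$ is therefore a combination of $s^{-5/2}$ and the powers $s^{-1/2-p}$, up to $o(1/s)$. The same holds for $J$, by \eqref{lapJ} and \eqref{small}. None of these powers is $s^{-2}$ or $s^{-1}$, so $\alpha_1=\alpha_0=0$. This proves \eqref{claim}. The case $1/2\in P$ follows by continuity in $p_0$, with $N$ and $(m,a,b)$ fixed.

\emph{Step 4: conclusion.} Write $1/\tau_\ell=\int_0^\infty e^{-w\tau_\ell}\dd w$ and substitute $w=\Psi(\lambda)$. By \eqref{stop}, \eqref{claim} and \eqref{lapJ},
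\[
\E[\Pi_{\tau_\ell}/\tau_\ell]=\int_{\lambda_0}^\infty e^{-\lambda\ell}\,\dd\Psi(\lambda)=\ell\int_{\lambda_0}^\infty e^{-\lambda\ell}\Psi(\lambda)\,\dd\lambda=\pi\ell^{-3/2}Z(\ell,0).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thdisk}}\label{secproof}

By scaling, it is enough to take $\mu=1$ and $|t_p|\le\eta$, and to prove that for every $\ell>0$,
\begin{equation}\label{goal}
\E\Big[\exp\Big(-\mu\ell^2A-\sum_{p\in P^\pm}t_p\,\ell^{2-|p|}T_p\Big)\Big]=Z(\ell,0).
\end{equation}
Assume first that $t_{-p}=-\overline{t_p}$. Then the sums over $p$ in \eqref{defZ}, \eqref{small} and \eqref{goal} are purely imaginary.

We check that $|\widetilde Z|=|Z|\le1$ everywhere if $\eta$ is small. By \eqref{small}, $|Z(s,y)|^2=1-4s^2\log\frac1s+O(s^2)$, which settles small $s$. The exponential bound of Lemma \ref{expansion} settles large $s$. On the remaining compact interval, use continuity in $t$ and the fact that $0<Z<1$ at $t=0$.

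Consider now
\[
\mathcal M_n=\exp\Big(-\sum_{p\in P^\pm}t_p\Gamma(|p|)\,\ell^{2-|p|}W_n(p)\Big)\prod_{|u|=n}\widetilde Z(\ell\ell_u,y_u).
\]
We have $\mathcal M_0=Z(\ell,0)$ and $|\mathcal M_n|\le1$. By \eqref{defW}, $\mathcal M_{n+1}$ is obtained from $\mathcal M_n$ by replacing each factor $\widetilde Z(\ell\ell_u,y_u)$ with
\[
\exp\Big(-\sum_{p\in P^\pm}t_p\Gamma(|p|)e^{ipy_u}(\ell\ell_u)^{2-|p|}(S_p^u-1)\Big)\prod_{i\geq1}\widetilde Z(\ell\ell_{ui},y_{ui}).
\]
Given the lengths and labels up to generation $n$, these new factors are independent and bounded by $1$. Their means are $\widetilde Z(\ell\ell_u,y_u)$, by Proposition \ref{loop} applied to the curve $x_\pm^{y_u}$. So $\mathcal M_n$ is a bounded martingale. By Lemma \ref{expansion}, (K4) and Theorem \ref{thcascade}, it converges to the exponential in \eqref{goal}. This proves \eqref{goal} for $t_{-p}=-\overline{t_p}$.

We have computed, near the origin, the Fourier transform of the law of $(T_p)_{p\in P}$ weighted by $e^{-\ell^2A}$. It extends analytically to a polydisc which does not depend on $\ell$. Apply the classical theorem on analytic characteristic functions \cite[Chapter 7]{Lu} along each line through the origin. It shows that the weighted law has the corresponding exponential moments. Both sides of \eqref{goal} are then analytic in this polydisc, and they agree on a maximal totally real subspace. Hence they are equal.\qed

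\subsection{Analysis of the boundary}\label{boundary}

\begin{proof}[Proof of Proposition \ref{moments}]
\emph{Item 1.} Let $I_1,I_2,I_3$ be the arcs of length $\pi/6$ centered at the cube roots of unity. Every ideal triangle with one vertex in each arc contains $0$. Put $n(\phi)=\min_j\nu(\phi(I_j))$.

For $s\in(0,1)$, cut $\partial\D$ at $k=\lceil2/s\rceil$ points into arcs of equal $\nu$-mass. If $n(\phi)>s$, then each $\phi(I_j)$ contains one of these points. So $\phi(0)$ lies in the ideal polygon which they span, whose hyperbolic area is $\pi(k-2)\le2\pi/s$. Integrating over $s$, we obtain the deterministic bound
\[
\int n(\phi)^a\,\dd\phi\le\frac{2\pi a}{a-1}.
\]
By the Cauchy--Schwarz inequality, $\Sigma_a^2\le C\int g(\phi)^{2a}n(\phi)^{-a}\dd\phi$. Let $H_h$ be the harmonic part of $h$. Then \eqref{palm} gives
\[
\E\,\Sigma_a^2\le C\,\E\Big[|\nu_h|^{2-a}\,\sup_{B(0,1/2)}e^{2aH_h}\,\max_j\nu_h(I_j)^{-a}\Big].
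\]
This is finite by H\"older's inequality and (K1), because $2-a<1$.

\emph{Item 2.} By conformal invariance and (K1), $\E[\cE(\chi\circ\phi^{-1})^{1/2}\mid H]\le Cg(\phi)^\gamma$. Since $\cE^{1/2}$ is a seminorm, $\E[\cE(1)^{1/2}]\le C\,\E\Sigma_\gamma$. This is finite because $\gamma>1$.

\emph{Item 3.} Let $\mathcal I_\gamma^\phi(f)$ be the integral of $f$ against the mean-normalized chaos of the Dirichlet GFF $X^0\circ\phi$. Then
\[
\cR_\beta(\D)=\int\mathcal I^\phi_\gamma\big(\chi\,\CR^{2\gamma-2}e^{\gamma H^\phi}\big)\,\dd\phi .
\]
By Lemma \ref{complex} in Appendix \ref{appB}, the integrand extends analytically in $\beta$, and its $L^q$ norm conditionally on $H$ is at most $Cg(\phi)^{\re\gamma}$. Apply Minkowski's inequality conditionally on $H$, and then item 1. It follows that the integrals over increasing compact sets of maps $\phi$ converge in $L^q$, uniformly for $\beta$ near $\beta_0$.
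\end{proof}

\section{Study of the sphere}\label{sphere}

On the cylinder, let $Y$ be an independent GFF whose mean on the circle $\{t=0\}$ is uniform in $[0,2\pi/p_0)$. For $p\in P^\pm$, let $\Theta_p$ be the variable $T_p$ of the unit area sphere. It is the limit of the tachyon masses of the sets $\{|t|\le j\}$ as $j\to\infty$; the convergence is part of the proof of Lemma \ref{neck}.

\begin{theorem}{\bf (Exact law on the sphere)}\label{thsphere}
For $\eta$ small and all couplings satisfying \eqref{range},
\begin{equation}\label{sph}
\int_0^\infty\E\Big[\exp\Big(-\mu a-\sum_{p\in P^\pm}t_p\,a^{1-|p|/2}\,\Theta_p\Big)\Big]\dd a=\partial_\mu\log m^2,
\end{equation}
where $m=m(\mu,t)$ is the parameter of the Fermi curve.
\end{theorem}

\begin{rem}
The area of the Liouville sphere has density $a^{-3}$. So \eqref{sph} says that the genus zero free energy $\mathcal F$ satisfies $\partial_\mu^3\mathcal F=-\partial_\mu\log m^2$. This is the prediction of the dispersionless Toda hierarchy \cite{KKK,AKK}.
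\end{rem}

On the unit length disk, put $\theta=(T_p/A^{1-|p|/2})_{p\in P^\pm}$. We define finite measures $\Lambda_\ell$ by
\[
\Lambda_\ell(F)=\E\big[\ell^2A^2e^{-\ell^2A}F(\ell^2A,\theta)\big],
\]
and we compute their limit as $\ell\to0$ in two ways.

\subsection{Shrinking the boundary in the formula}

Consider $B=x_+'\partial_\mu x_--x_-'\partial_\mu x_+$, where the derivatives in $\mu$ are taken at fixed $t$ and $v$. It is a Laurent polynomial in $e^{p_0v}$. For large $v$, \eqref{string} gives $x_-=\mathsf F(x_+,\mu)$ with $\partial_\mu\mathsf F=x_+^{-1}+O(x_+^{-1-p_0})$. Hence $B=x_+'\partial_\mu\mathsf F$ tends to $1$ at $+\infty$. By symmetry it tends to $1$ at $-\infty$, so $B\equiv1$. An integration by parts now yields
\begin{equation}\label{dmu}
\partial_\mu Z(\ell,0)=-\ell^2\int_\R e^{-\ell x}B\,\dd v=-\ell^2\int_\R e^{-\ell x(v)}\dd v .
\end{equation}
Replacing $x(v)$ by $me^{|v|}$ changes the last integral by $O(\ell^{p_0})$. So this integral equals $-2\log(\ell m)+\mathrm{const}+o(1)$, uniformly on $\cN$. By Cauchy's formula, $\ell^{-2}\partial_\mu^2Z(\ell,0)\to\partial_\mu\log m^2$.

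By scaling, \eqref{goal} holds for all $\mu$ near $1$. Thus $\ell^{-2}\partial_\mu^2Z(\ell,0)$ is the integral of $\exp(-(\mu-1)a-\sum_pt_pa^{1-|p|/2}\theta_p)$ against $\Lambda_\ell(\dd a,\dd\theta)$. We apply the continuity theorem for Laplace transforms in the variables $a$ and $a^{1-|p|/2}\theta_p$. It shows that $\Lambda_\ell$ converges weakly to a probability measure $\Lambda$, whose transform is $\partial_\mu\log m^2$ and whose first marginal is $e^{-a}\dd a$. It remains to prove that
\begin{equation}\label{ident}
\Lambda(F)=\int_0^\infty e^{-a}\,\E F(a,\Theta)\,\dd a
\end{equation}
for bounded continuous $F$.

\subsection{Shrinking the boundary in the field}

We root the disk at a point sampled from its area. The Bessel structure around such a point is classical; see \cite{Po18,Wo}.

For $z\in B(0,1/4)$, parametrize $B(z,1/2)$ by $z+\frac12e^{-t+i\vartheta}$, $t\ge0$. Set $b_t=h_{e^{-t}/2}(z)-h_{1/2}(z)-2t$. This is a Brownian motion with drift $-2$. It is independent of the rest of the field, by which we mean $h$ outside $B(z,1/2)$ and $h-b$ inside.

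For $K>0$, define a law $\Pb_{z,K}$ as follows. The rest of the field is tilted by $e^{2h_{1/2}(z)}$. Independently, $b$ is a driftless Brownian motion until the time $\sigma_K$ at which it hits $K$, and then continues as $K$ minus a three-dimensional Bessel process. Under $\Pb_{z,K}$, the variables $A$ and $\theta$ refer to the field $h-\log|\nu_h|$.

\begin{lemma}\label{root}
There is a finite measure $\varpi$ on $B(0,1/4)$ such that, for measurable $F\ge0$,
\[
\E[A\,F(A,\theta)]=\int\varpi(\dd z)\int_0^\infty\E_{z,K}[F(A,\theta)]\,\dd K .
\]
\end{lemma}

\begin{proof}
Apply \eqref{palm} to the functional $M'(\chi)\,\E[F\mid X]$. The factor $|\nu_h|^2$ cancels, and we get $\E[AF]=C\,\E[M'_h(\chi)F]$.

Put $a_t(z)=h_{1/2}(z)+b_t(z)$, and for $k>0$ consider the measures
\[
(k-a_t(z))\,\ind_{\{\sup_{s\le t}a_s(z)<k\}}\,e^{2a_t(z)+2t}\,\chi(z)\,\dd z .
\]
By \cite[Theorem 1.1, Sections 2.3 and 3.1]{Po18}, applied conditionally on $H_h$, they are uniformly integrable in $t$. Moreover they converge in probability to a fixed multiple of $\chi M'_h$, on an event whose probability tends to $1$ as $k\to\infty$. Along a subsequence, they therefore converge weakly in $L^1$ to measures which increase to this multiple of $\chi M'_h$ as $k\to\infty$.

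Weighting by the density at $z$ tilts the rest of the field by $(k-a_0)_+e^{2a_0}$. It also turns $k-a_t$ into a three-dimensional Bessel process started from $k-a_0$. By Williams' decomposition at the minimum \cite{RY}, $(k-a_0)$ times the resulting law of $b$ is the integral over $K\in(0,k-a_0)$ of its law under $\Pb_{z,K}$. We let $t\to\infty$, then $k\to\infty$, and conclude by monotone convergence.
\end{proof}

\begin{lemma}\label{neck}
Under $\Pb_{z,K}$, as $K\to\infty$, the variable $\log A-2K$ is tight and $\theta$ converges in law to $\Theta$. Moreover $\sup_{z,K}\E_{z,K}[(e^{-2K}A)^{-s}]<\infty$ for some $s>0$.
\end{lemma}

\begin{proof}
The field $h$ is the sum of a whole-plane GFF and an independent harmonic function. In cylinder coordinates, the field on $B(z,1/2)$ is therefore $b_t+h^\dagger+\mathfrak h$. Here $h^\dagger$ is the stationary lateral field. The function $\mathfrak h$ converges to a constant as $t\to\infty$, and $\sup|\mathfrak h|$ has all exponential moments. The tilt only shifts $\mathfrak h$. The pair $(h^\dagger,\mathfrak h)$, together with the field outside $B(z,1/2)$, is independent of $b$, and its law does not depend on $K$.

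By Williams' time reversal theorem, we may write $b_{\sigma_K+t}=K-\bes(t)$ for $t\ge-\sigma_K$. Here $\bes$ is a fixed two-sided Bessel process and $\sigma_K\to\infty$.

Let $\omega_j=\sup_{[j,j+1]}e^{-\bes}$, and consider the block $t-\sigma_K\in[j,j+1]$. Its area is at most $e^{2K+2\sup|\mathfrak h|}\,\omega_j^2\,\xi_j$. The $L^2$ norm of its tachyon of momentum $\beta$, conditionally on $h$, is at most $e^{\gamma K+\gamma\sup|\mathfrak h|}\,\omega_j^\gamma\,\xi_j$. In these bounds $(\xi_j)$ is a stationary sequence determined by $h^\dagger$ and independent of $\bes$. It has a finite moment of some positive order, by (K1) and H\"older's inequality.

Since $\sum_j\omega_j^s<\infty$ almost surely for every $s>0$, the blocks with $|j|\geq j_0$ contribute an amount which, after division by $e^{2K}$ or $e^{\gamma K}$, tends to $0$ in probability as $j_0\to\infty$, uniformly in $K$. The same bounds show that the area and the tachyons of the sphere are well defined. The region outside $B(z,1/2)$ has finite area and energy by Propositions \ref{polyakov} and \ref{moments}. Their law does not depend on $K$, so this region is negligible. The point $z$ carries neither area nor energy.

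On the window $|t-\sigma_K|\le j_0$, the function $\mathfrak h$ is asymptotically constant, and constants cancel in $\theta$. On the same window, the lateral part of $Y$ converges in total variation to that of the cylinder GFF, and its circle averages have independent Brownian increments. The first of these averages is conditionally Gaussian with diverging variance, so it becomes uniform modulo $2\pi/p_0$. This proves the first two assertions.

For the last one, bound $A$ from below by $c\,|\nu_h|^{-2}$ times the area of the block $j=0$, and use (K1) and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thsphere}]
By a change of variables and Lemma \ref{root},
\[
\int_0^L\Lambda_{e^{-r}}(F)\,\dd r=\frac12\int\varpi(\dd z)\int_0^\infty\E_{z,K}\Big[\int_{e^{-2L}A}^{A}e^{-a}F(a,\theta)\,\dd a\Big]\dd K .
\]
Divide by $L$ and let $L\to\infty$. The left-hand side tends to $\Lambda(F)$.

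If $K/L$ is fixed in $(0,1)$, the inner expectation tends to the right-hand side of \eqref{ident}, by Lemma \ref{neck}. For $K>L$, it is at most $\|F\|_\infty\E_{z,K}[\exp(-e^{-2L}A)]\le Ce^{-2s(K-L)}$, so these values of $K$ contribute $O(1/L)$. Hence \eqref{ident} holds up to a multiplicative constant, and $F=1$ shows that the constant is $1$. This gives \eqref{sph} for $\mu$ near $1$, and scaling gives the general case.
\end{proof}

\section{Applications in $2D$-string theory}\label{appl}

Take $P=\{\beta\}$ and write $t_\pm=t_{\pm\beta}$. The string equations \eqref{string} are then solved by
\begin{equation}\label{SL}
x_\pm(v)=me^{\pm v}+t_\mp\,m^{\beta-1}e^{\pm(1-\beta)v},\qquad \mu=m^2+(1-\beta)\,t_+t_-\,m^{2\beta-2}.
\end{equation}
The second relation is the equation of state of sine-Liouville gravity \cite{KKK,AKK}.

\subsection{The Mittag-Leffler law}

\begin{corollary}
For every $\beta\in(0,1)$, the variable $\Theta_\beta$ has the law of $e^{iU}\sqrt{(1-\beta)\,\mathsf M}$. Here $U$ is uniform on $[0,2\pi)$, and $\mathsf M$ is an independent Mittag-Leffler variable of parameter $1-\beta$.
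\end{corollary}

\begin{proof}
Rotation invariance comes from the uniform constant in $Y$. Put $q=1-\beta$. Lagrange inversion in \eqref{SL} gives
\[
\partial_\mu\log m^2=\sum_{n\ge0}\frac{(-q\,t_+t_-)^n}{n!}\,\partial_\mu^n\mu^{-1-nq}=\sum_{n\ge0}\frac{(q\,t_+t_-)^n}{n!}\,\frac{\Gamma(1+n+nq)}{\Gamma(1+nq)}\,\mu^{-1-n-nq}.
\]
The coefficient of $(t_+t_-)^n$ on the left of \eqref{sph} is $(n!)^{-2}\,\E|\Theta_\beta|^{2n}\,\Gamma(1+n+nq)\,\mu^{-1-n-nq}$. This proves \eqref{ML}, and these moments determine the law.
\end{proof}

Integrating against $a^{-3}e^{-\mu a}\dd a$, we obtain for $n\ge2$ the amplitudes
\[
\big\langle T_\beta^{\,n}\,T_{-\beta}^{\,n}\big\rangle=n!\,(1-\beta)^n\,\frac{\Gamma(n(2-\beta)-2)}{\Gamma(1+n(1-\beta))}\,\mu^{2-n(2-\beta)}.
\]
Up to normalization, this is Moore's formula \cite[(3.9)]{Mo}. As $\beta\to1$, the variable $\Theta_\beta/\sqrt{1-\beta}$ converges to a standard complex Gaussian. This is consistent with the white noise limit at the triple point, conjectured in \cite{LRV} and proved in \cite{La}.

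\begin{rem}
The normalization \eqref{norm} hides the leg factors of string theory. By \eqref{palm}, $\E\cR_\beta(\D)=C_0\,\E[|\nu_h|^\beta\,\cR_\beta^h(\chi)]$, where $\cR^h_\beta$ is built from $h$. Let $\chi$ concentrate at $0$. The Girsanov formula shows that this is a constant times $\E|\nu_h|^\beta$. Since $|\nu_h|$ is a multiple of an inverse exponential variable \cite{Re}, we get $c_\beta=C_1C_2^\beta\,\Gamma(\beta)/\Gamma(1-\beta)$, with $C_1$ and $C_2$ independent of $\beta$.
\end{rem}

\subsection{Sine-Liouville gravity and its critical point}

With a single momentum, the restriction \eqref{range} can be removed.

\begin{corollary}
Consider the unit length disk and $\beta\in(0,1)$.
\begin{enumerate}
\item Let $t_+=i\xi$ and $t_-=i\bar\xi$ with $\xi\in\mathbb C$. Then \eqref{main} holds for every $\mu>0$, with $m$ the unique positive solution of \eqref{SL}.
\item Let $t_+=t_-=t$ be real and nonzero. Then $\mathcal Z(\mu)=\E[e^{-\mu A-2t\re T_\beta}]$ is finite if and only if
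\[
\mu\ge\mu_c=\frac{2-\beta}{1-\beta}\,\big((1-\beta)|t|\big)^{2/(2-\beta)}.
\]
In this range it is given by \eqref{main}, with $m$ the largest positive solution of \eqref{SL}. Moreover, for some $k_1,k_2>0$, as $\mu\downarrow\mu_c$,
\[
\mathcal Z(\mu)=\mathcal Z(\mu_c)-k_1(\mu-\mu_c)+k_2(\mu-\mu_c)^{3/2}+O((\mu-\mu_c)^2).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases \eqref{main} holds for large $\mu$, and its right-hand side is analytic in $m>0$. In item 1, the map $m\mapsto\mu$ has positive derivative and its range contains $(0,\infty)$. Both sides are thus analytic in $\mu>0$, and they agree.

In item 2, the map $m\mapsto\mu$ has a nondegenerate minimum $\mu_c$ at $m_c=((1-\beta)|t|)^{1/(2-\beta)}$. The Laplace transform of a positive measure is singular at its abscissa of convergence. So \eqref{main} holds for all $\mu>\mu_c$, and also at $\mu_c$ by monotone convergence.

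By \eqref{dmu} and analyticity, $\mathcal Z'(\mu)=-Q(m)$, where $Q(m)=\int_\R e^{-x}\dd v$. At $m=m_c$ we have
\[
\partial_mx=2\cosh v-2\operatorname{sgn}(t)\cosh((1-\beta)v),
\]
which is positive for $v\neq0$. Hence $Q'(m_c)<0$. Since $m-m_c$ is asymptotic to a positive multiple of $\sqrt{\mu-\mu_c}$, the expansion follows. In particular $\mathcal Z$ is singular at $\mu_c$, so it is infinite for $\mu<\mu_c$.
\end{proof}

The exponent $3/2$ is that of the Brownian disk, whose area has a density decaying like $a^{-5/2}$. At the level of the partition function, this confirms the flow from $c=1$ to pure gravity predicted in \cite{Mo,HK}.

\appendix

\section{The critical disk and the Polyakov measure}\label{appA}

\begin{proof}[Proof of Proposition \ref{polyakov}]
For $\alpha<2$, let $Q=2/\alpha+\alpha/2$. Let $\nu^\alpha$ be the boundary measure of $\alpha$-Liouville quantum gravity divided by $4-2\alpha$, and let $X_\alpha$ be the $\alpha$-quantum disk with $|\nu^\alpha|=1$. We normalize $\nu$ as the limit of $\nu^\alpha$, and we use three results.
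\begin{itemize}
\item The quantum disk measure, embedded by a Haar distributed map, is a multiple of the law of $h+c$ under $e^{-Qc}\dd c$ \cite[Theorem 1.2]{AHS}. After fixing the length, this gives \eqref{palm} for $X_\alpha$, with the weight $|\nu_h^\alpha|^{2Q/\alpha}$ and the field $h-\frac2\alpha\log|\nu_h^\alpha|$.
\item As $\alpha\uparrow2$, $(X_\alpha,\nu^\alpha)$ converges in law to $(X,\nu)$, for the $H^{-1}_{\rm loc}$ and weak topologies \cite[Lemma 4.5]{AHPS}.
\item As $\alpha\uparrow2$, $\nu^\alpha_h$ converges to $\nu_h$ in probability \cite[Section 4.1]{APS2}.
\end{itemize}
Let $\mathsf b(\nu)\in\D$ be the conformal barycenter of $\nu/|\nu|$ \cite{DE}. It is equivariant, and it is weakly continuous on non-atomic measures. Fix $r\in(0,1)$ such that $\Pb(|\mathsf b(\nu_h)|=r)=0$ and $\Pb(|\mathsf b(\nu_h)|<r)>0$.

The Haar measure of $\{\phi:|\phi^{-1}(\mathsf b)|<r\}$ is finite and does not depend on $\mathsf b$. Choose $\phi$ uniformly in this set, with $\mathsf b$ the barycenter of $X_\alpha$. By the first result, the field $X_\alpha$ in the embedding $\phi$ has the law of $h-\frac2\alpha\log|\nu_h^\alpha|$ weighted by
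\[
w_\alpha=|\nu_h^\alpha|^{2Q/\alpha}\,\ind_{\{|\mathsf b(\nu^\alpha_h)|<r\}} .
\]
By the second result, these laws converge to that of $X$ embedded in the same way. By the third, $w_\alpha$ converges in probability to $w=|\nu_h|^2\ind_{\{|\mathsf b(\nu_h)|<r\}}$.

It remains to show that the weights are uniformly integrable. The harmonic part of $h$ vanishes at $0$, so $(h,\chi)$ depends only on the Dirichlet part of $h$. Its law is therefore unaffected by the weight. Testing the convergent fields against $\chi$, we find that $\log|\nu_h^\alpha|$ is tight under the weighted laws. In other words, $\E[w_\alpha\ind_{\{w_\alpha>k\}}]/\E w_\alpha\to0$ as $k\to\infty$, uniformly in $\alpha$ near $2$. This implies first that $\E w_\alpha$ is bounded, and then that the $w_\alpha$ are uniformly integrable.

So $X^\phi$ has the law of $h-\log|\nu_h|$ weighted by $w$. Since $w$ depends only on the harmonic part of $h$, this is the required embedding. We have also proved \eqref{palm} for $F$ supported on $\{|\mathsf b|<r\}$, with a constant which a priori depends on $r$. Comparing two values of $r$ shows that it does not, and we let $r\uparrow1$.
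\end{proof}

\section{Chaos with a nearly real parameter}\label{appB}

Estimates of the following kind are standard. We include a proof of the form that we need.

\begin{lemma}\label{complex}
Let $X^0$ be a Dirichlet GFF on $\D$, let $\gamma_0\in(1,2)$ and $q=2/\gamma_0$. For bounded $f$ supported in $B(0,1/4)$, let $\mathcal I_\gamma(f)$ be the integral of $f$ against the mean-normalized chaos $e^{\gamma X^0}$. Then $\gamma\mapsto\mathcal I_\gamma(f)$ extends analytically, with values in $L^q$, to a complex neighborhood of $\gamma_0$ which does not depend on $f$. On this neighborhood $\|\mathcal I_\gamma(f)\|_q\le C\|f\|_\infty$.
\end{lemma}

\begin{proof}
Divide $[-1/2,1/2]^2$ into dyadic squares of side $2^{-n}$. Let $\varphi_n$ be the conditional mean of $X^0$ given its values outside the open squares. For $z$ in a square $O$, the variance $v_n(z)$ of $\varphi_n(z)$ is at most $-\log\mathrm{dist}(z,\partial O)$.

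Put $e_n=e^{\gamma\varphi_n-\gamma^2v_n/2}$. Then $\E|e_n(z)|^q=e^{\rho\,v_n(z)}$, where $2\rho=q^2(\re\gamma)^2-q\re(\gamma^2)$. At $\gamma_0$ we have $\rho=2-\gamma_0$, which is smaller than both $1$ and $2(q-1)$. These inequalities persist in a neighborhood of $\gamma_0$. In particular, the average of $\E|e_n|^q$ over a square is $O(2^{n\rho})$.

The process $\int fe_n$ is a martingale. Its increment is a sum of conditionally independent centered terms, one for each square. By the von Bahr--Esseen and Jensen inequalities,
\[
\E\Big|\int f\,(e_{n+1}-e_n)\Big|^q\le C\|f\|_\infty^q\,2^{-n(2(q-1)-\rho)} .
\]
So these analytic functions of $\gamma$ converge uniformly in $L^q$. For real $\gamma$ they are the conditional expectations of $\mathcal I_\gamma(f)$, and their limit is $\mathcal I_\gamma(f)$.
\end{proof}

\end{document}
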